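\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Carleman estimates, many-body dynamics, and the Runge--Gross theorem for Coulomb and critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Runge--Gross theorem, on which time-dependent density functional theory is built, states that the density of an evolving quantum system determines the external potential. Its classical proof expands the density in powers of time and is known to break down for Coulomb interactions. We prove the theorem for any number of particles in $\R^3$, with an interaction and time-analytic external potentials in $L^{3/2}+L^\infty$, for ground states and for a large class of other initial states. The unique continuation step of the proof uses an $L^p$ Carleman estimate and an elliptic lifting, as in the work of Le Balc'h and Thabouti. For positive densities, we also remove the analyticity in time and obtain Lipschitz stability, both on the torus and for external charges confined to a bounded region of $\R^3$.
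\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $N\geq1$ and let $w$ be a real even function on $\R^3$. A real external potential $v$ defines the $N$-particle Hamiltonian
\[
H(v)=-\Delta+\Sigma v+W,\qquad \Sigma v(x)=\sum_{i=1}^Nv(x_i),\qquad W(x)=\sum_{i<j}w(x_i-x_j),
\]
and, when $v$ depends on time, the evolution problem
\begin{equation}\label{S}
i\partial_t\Psi=H(v(t))\Psi\quad\text{on }[0,T],\qquad \Psi(0)=\Psi_0 .
\end{equation}
The density of a state is the function $\rho_\Psi$ on $\R^3$ such that $\int g\rho_\Psi=\int(\Sigma g)|\Psi|^2$ for all bounded $g$. A class of potentials has the Runge--Gross property at $\Psi_0$ if the solutions $\Psi_1,\Psi_2$ produced by any two of its members $v_1,v_2$ satisfy
\begin{equation}\tag{RG}\label{RG}
\rho_{\Psi_1(t)}=\rho_{\Psi_2(t)}\ \text{ for all }t\in[0,T]\quad\Longrightarrow\quad v_1(t,x)-v_2(t,x)=c(t).
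\end{equation}
This is the dynamical analogue of the Hohenberg--Kohn theorem \cite{HK}. It allows time-dependent density functional theory to regard every observable as a functional of the density; see \cite{Penz,Can} for mathematical accounts.

Runge and Gross \cite{RuG} derived \eqref{RG} in 1984 for potentials that are analytic in time, by comparing the successive time derivatives of the two densities at $t=0$. These derivatives need not exist when the potentials are singular. Yang, Maitra and Burke \cite{YMB} exhibited non-analytic densities created by cusps, and argued formally that the conclusion should survive. Fournais, Lampart, Lewin and {\O}stergaard S{\o}rensen \cite{FLLS} gave conditions, satisfied by smooth potentials, under which the argument is rigorous. They also showed that for the Coulomb interaction the expansion stops at a finite order, apart from trivial cases. This left \eqref{RG} open for atoms and molecules.

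A second question is whether analyticity in time is needed. It can be dispensed with for the problem linearized at a ground state, by van Leeuwen's Laplace transform argument \cite{vL2}, and on finite lattices under a nondegeneracy condition \cite{FT}; see also \cite{MDP}. In the continuum, Ruggenthaler and van Leeuwen \cite{RvL} proposed a fixed-point scheme. It rests on estimates that, to our knowledge, have not been established; see \cite{Penz}.

Singular potentials raise a related difficulty in elliptic unique continuation. Le Balc'h and Thabouti \cite{LT} overcome it in four steps. They conjugate the operator by an exponential weight, freeze the coefficients on the scale selected by the weight, solve the frozen equation explicitly on each spectral layer, and estimate the layers by a restriction theorem. They then apply unique continuation from the boundary to an elliptic lifting of spectral sums. This scheme never differentiates the potential.

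The purpose of this article is to prove \eqref{RG} for time-analytic potentials in Lieb's class $L^{3/2}+L^\infty$ \cite{Lieb}, which contains the Coulomb potentials. The unique continuation step uses spectral layers and an elliptic lifting, as in \cite{LT}. A separate energy argument gives \eqref{RG} without analyticity, in a quantitative form, when the density is positive.

\section{Main results and discussion}
Let $\cH$ be $L^2(\R^{3N};(\mathbb C^q)^{\otimes N})$, or its fermionic or bosonic subspace. Set $\cH^1=\cH\cap H^1$, and let $\cH^{-1}$ be its antidual. We write
\[
\cX=L^{3/2}(\R^3;\R)+L^\infty(\R^3;\R)
\]
and assume $w\in\cX$. For $v\in\cX$, Sobolev's inequality shows that $\Sigma v$ and $W$ are infinitesimally form bounded with respect to $-\Delta$. Thus $H(v)$ maps $\cH^1$ to $\cH^{-1}$ and defines a self-adjoint operator in $\cH$, bounded from below. If $v\in C^2([0,T];\cX)$ and
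\begin{equation}\label{comp}
\Psi_0\in\cH^1,\qquad H(v(0))\Psi_0\in\cH^1,
\end{equation}
then \eqref{S} has a unique solution in $C^1([0,T];\cH^1)$; see Lemma \ref{lem-evol}.

A state has \emph{bounded energy} for $H(v_0)$ if it lies in the range of $\mathbf 1_{(-\infty,E]}(H(v_0))$ for some $E$. These states are dense and include all finite sums of eigenstates. They satisfy \eqref{comp} whenever $v(0)-v_0\in W^{1,\infty}$, and in particular when $v(0)=v_0$.

\subsection{Weighted estimates}
The three propositions below are the tools for Theorem \ref{thm-RG}. The first is obtained with the weight $e^{-\tau t}$, and replaces the Taylor expansion of the density.

\begin{proposition}\label{prop-time}
Let $v\in C^2([0,T];\cX)$, $H(t)=H(v(t))$, $k\in\N$ and $Z\in C^1([0,T];\cH^{-1})$. Let $\phi\in C([0,T];\cH^1)$ solve
\begin{equation}\label{eq-phi}
i\dot\phi=H(t)\phi+t^kZ(t),\qquad\phi(0)=0 .
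\end{equation}
If $\Re\langle\phi(t),Z(t)\rangle=0$ on $[0,T]$, then $\xi=Z(0)$ belongs to $\cH^1$ and
\begin{equation}\label{eq-id}
\langle\xi,H(0)\xi\rangle=\Re\langle\xi,i\dot Z(0)\rangle .
\end{equation}
\end{proposition}
The regularity required here does not depend on $k$. This is how we avoid the obstruction found in \cite{FLLS}.

For the estimate in space, set $n=3N+1$ and $y=(s,x)\in\R\times\R^{3N}$. Let $\mathcal A\subset\R^N$ consist of the unit vectors $e_i$ and $(e_i-e_j)/\sqrt2$, $i<j$. For $a\in\mathcal A$ define
\[
\pi_ay=\sum_ja_jx_j\in\R^3,\qquad
\|u\|_{Y_a^p}=\Big(\int_{\R^3}\|u\|^p_{L^2(\pi_a^{-1}(z))}\,dz\Big)^{1/p}.
\]
Then $\Sigma v+W=\sum_aV_a\circ\pi_a$ with $V_a\in\cX$. The inequalities of Minkowski, Sobolev and H\"older give
\begin{equation}\label{sob}
\|u\|_{Y_a^6}\leq C\|\nabla u\|_{L^2},\qquad
\|(V_a\circ\pi_a)u\|_{Y_a^{6/5}}\leq\|V_a\|_{L^{3/2}}\|u\|_{Y_a^6}.
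\end{equation}

\begin{proposition}[Carleman estimate]\label{prop-carl}
There is $C>0$ with the following property. Let $\tau=\sigma+\frac n2-1$ with $\sigma\in\N+\frac52$. Let $u\in H^1(\R^n)$ and $f_a\in Y_a^{6/5}$ have compact support in $\R^n\setminus\{0\}$, with $\Delta u=\sum_af_a$. Then
\begin{equation}\label{carl}
\sum_{b\in\mathcal A}\big\||y|^{-\tau}u\big\|_{Y_b^6}\leq C\sum_{a\in\mathcal A}\big\||y|^{-\tau}f_a\big\|_{Y_a^{6/5}} .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop-ucp}
Let $v_0\in\cX$. A nonzero state of bounded energy for $H(v_0)$ is nonzero almost everywhere.
\end{proposition}

Estimate \eqref{carl} is a mixed-norm form of the inequality of Jerison and Kenig \cite{JK}. The theorems of \cite{LT} cannot be applied directly: they would require potentials in $L^p$ with $p>(3N+1)/2$, which excludes the Coulomb potential when $N\geq2$. For eigenstates and potentials in $L^p_{\rm loc}$, $p>2$, Proposition \ref{prop-ucp} is due to Garrigue \cite{Gar}. We need the exponent $3/2$ and non-stationary states, so a complete proof is included.

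\subsection{The Runge--Gross theorem}
\begin{theorem}\label{thm-RG}
Let $w\in\cX$ and $v_1,v_2\in C^\infty([0,T];\cX)$, and let $\Psi_0\neq0$ satisfy \eqref{comp} for $v_1$ and $v_2$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\Psi_0$ is a ground state in $\cH$, possibly degenerate, of $H(v_0)$ for some $v_0\in\cX$;
\item[(b)] $\rho_{\Psi_0}>0$ almost everywhere, and $\partial_t^k(v_1-v_2)(0)\in W^{1,1}_{\rm loc}(\R^3)$ for every $k$.
\end{enumerate}
If $\rho_{\Psi_1}=\rho_{\Psi_2}$ on $[0,T]$, then $\partial_t^k(v_1-v_2)(0)$ is constant in space for every $k$. In particular, \eqref{RG} holds when $v_1-v_2:[0,T]\to\cX$ is real analytic.

The condition on $\rho_{\Psi_0}$ in (b) holds for every nonzero state of bounded energy for some $H(v_0)$, $v_0\in\cX$.
\end{theorem}

For a molecule, take $w=1/|x|$, $v_0=-\sum_mz_m/|x-R_m|$ and $v_j=v_0+u_j(t)$. The theorem applies to every nonzero state of bounded energy if the $u_j$ are analytic with values in $W^{1,\infty}$. For a ground state, it also applies to all analytic $u_j$ with values in $\cX$ and $u_j(0)=0$. The exponent $3/2$ cannot be lowered, since $H(v)$ would no longer be bounded from below in general.

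\subsection{Uniqueness and stability without analyticity}
In this subsection the particles live in $X=\R^3$ or in a flat torus $X=\mathbb T^3$, with the same definitions. Let $\mathcal K=L^2(X;\R)+L^\infty(X;\R)$, which again contains the Coulomb potential.

\begin{theorem}\label{thm-stab}
Let $w\in\mathcal K$ and $v_1,v_2\in C^2([0,T];\mathcal K)$. For $j=1,2$, let $\Psi_j$ solve \eqref{S} with potential $v_j$ and an initial state satisfying \eqref{comp}, and set $\rho_j=\rho_{\Psi_j}$. Assume that one of the following holds for all $t\in[0,T]$:
\begin{enumerate}
\item[(i)] $X=\mathbb T^3$, $\rho_2(t)>0$ on $X$, and $(v_1-v_2)(t)$ has mean zero;
\item[(ii)] $X=\R^3$ and, for a fixed $R>0$, $\rho_2(t)>0$ on $\{|x|\leq R\}$, while $(v_1-v_2)(t)$ is harmonic in $\{|x|>R/2\}$ and tends to $0$ at infinity.
\end{enumerate}
Set $r=\rho_1-\rho_2$ and $\mathcal D(t)=\|r\|_{W^{2,3/2}}+\|\partial_tr\|_{L^1\cap L^3}+\|\partial_t^2r\|_{W^{-2,3/2}}$. Then
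\begin{equation}\label{stab}
\sup_{[0,T]}\|\Psi_1-\Psi_2\|_{H^1}+\|v_1-v_2\|_{L^2(0,T;\cX)}\leq C\big(\|\Psi_1(0)-\Psi_2(0)\|_{H^1}+\|\mathcal D\|_{L^2(0,T)}\big).
\end{equation}
The constant depends on $(v_1,\Psi_1)$ only through bounds for $\sup_t\|v_1\|_{\mathcal K}$ and $\sup_t\|\Psi_1\|_{H^2}$. In particular, equal initial states and equal densities imply $v_1=v_2$.
\end{theorem}

The conditions on the mean and on the limit at infinity merely fix the function $c(t)$. Harmonicity in (ii) says that the charges creating $v_1$ and $v_2$ agree outside a ball. The density is continuous in $(t,x)$, so if it is initially positive on the relevant set, uniqueness holds up to its first zero there.

The following questions are not settled here.
\begin{itemize}
\item \emph{Non-analytic potentials in general.} We do not know whether Theorem \ref{thm-stab} extends past a zero of the density, or to $\R^3$ with no condition at infinity.
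\item \emph{Excited states.} We do not know whether the spatial regularity in (b) can be dropped.
\item \emph{Existence.} We do not study which densities are produced by a potential.
\end{itemize}

\subsection{Proof strategies}
\noindent{\bf Strategy for Theorem \ref{thm-RG}.} Let $g$ be the first non-constant Taylor coefficient of $v_1-v_2$. The difference $\Psi_1-\Psi_2$ solves \eqref{eq-phi}, and \eqref{eq-id} becomes a weak form of the identity $\int\rho_{\Psi_0}|\nabla g|^2=0$ of \cite{RuG}. Unique continuation then shows that $g$ is constant.

\medskip\noindent{\bf Strategy for Theorem \ref{thm-stab}.} The force balance equation of \cite{vL1}, used by duality, bounds $v_1-v_2$ by one derivative of $\Psi_1-\Psi_2$. This derivative is recovered from a cancellation in the relative energy, in the spirit of weak--strong uniqueness for fluids \cite{Daf}.

\medskip\noindent{\bf Strategy for Proposition \ref{prop-time}.} The weight localizes the equation to times of order $1/\tau$. We freeze the operator on this scale (compare \cite{LT}), invert it explicitly, and absorb the freezing error. The positive quantity which remains is the one used for linear response in \cite{vL2}.

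\medskip\noindent{\bf Strategy for Propositions \ref{prop-carl} and \ref{prop-ucp}.} We build a parametrix layer by layer, as in \cite[Section 5]{LT}. The layers must respect the product structure of $\R^{3N}$, so we take those of the harmonic oscillator, as is done for the heat equation in \cite{EV,KoT,JLR}. The restriction estimate combines an observation of Iorio and O'Carroll \cite{IO} with a summation over level sets in the manner of \cite{KeT}. Proposition \ref{prop-ucp} follows from the lifting of \cite{LR}, a doubling inequality (compare \cite{MZ}), and a blow-up at a boundary point (compare \cite{AEK}).

\medskip\noindent{\bf Outline.} The two theorems are proved in Sections \ref{sec-RG} and \ref{sec-stab}, and the three propositions in Sections \ref{sec-time}--\ref{sec-carl}. The appendix treats the evolution problem.

\medskip\noindent{\bf Notations.}
\begin{itemize}
\item $\N=\{0,1,\dots\}$, and $B_\varrho$ is the ball of radius $\varrho$ centred at the origin.
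\item Scalar products and duality pairings $\langle\cdot,\cdot\rangle$ are antilinear on the left. Sums over spin indices are implicit.
\item $\|\cdot\|_{\pm1}$ denote norms on $\cH^{\pm1}$, and a dot is a time derivative.
\end{itemize}

\section{Proof of the Runge--Gross theorem}\label{sec-RG}
We first give a meaning to $\Psi_0\nabla(\Sigma g)$ when $g$ has no regularity.

\begin{lemma}\label{lem-chain}
Let $v,g\in\cX$, $H=H(v)\geq1$ and $G=\Sigma g$. Assume that $\Psi_0$, $\Phi=H\Psi_0$ and $\xi=G\Psi_0$ belong to $\cH^1$, and set $D=\nabla\xi-G\nabla\Psi_0$. Then
\begin{equation}\label{D-bound}
\int|D|^2\leq\langle\xi,H\xi\rangle-\Re\langle\xi,G\Phi\rangle .
\end{equation}
Moreover, let $\beta\in C^1(\R;\R)$ have a compactly supported derivative. Then $\beta(G)\Psi_0\in\cH^1$ and, for every $v'\in\cX$,
\begin{equation}\label{quad}
\langle\beta(G)\Psi_0,H(v')\beta(G)\Psi_0\rangle-\Re\langle\beta(G)^2\Psi_0,H(v')\Psi_0\rangle=\int\beta'(G)^2|D|^2 .
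\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a chain rule.} We claim that $\beta(G)\Psi_0$ and $\beta(G)\xi$ belong to $\cH^1$, with
\begin{equation}\label{chain}
\nabla(\beta(G)\Psi_0)=\beta(G)\nabla\Psi_0+\beta'(G)D,\qquad
\nabla(\beta(G)\xi)=\beta(G)\nabla\xi+G\beta'(G)D .
\end{equation}
The right-hand sides are in $L^2$, because $G$ is bounded where $\beta'(G)\neq0$. Since $G$ is symmetric, multiplication by $\beta(G)$ preserves $\cH$. It is therefore enough to prove \eqref{chain} on almost every line parallel to a coordinate axis.

By \eqref{sob}, $\Delta\Psi_0\in L^{6/5}_{\rm loc}$, so $\Psi_0\in W^{2,6/5}_{\rm loc}$. Hence, on almost every such line, $\Psi_0$ is $C^1$, $\xi$ is $H^1$, and $G$ is locally integrable. If $\Psi_0(p)=0\neq\xi(p)$ at a point $p$ of the line, then $|G|\geq c/|\cdot-p|$ near $p$, which is impossible. So $\xi$ vanishes at every zero of $\Psi_0$ on the line.

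On each component interval of $\{\Psi_0\neq0\}$, the function $G=\Re(\overline\Psi_0\xi)/|\Psi_0|^2$ is locally absolutely continuous, and $G'\Psi_0=\xi'-G\Psi_0'$. This gives \eqref{chain} on the interval. The two functions tend to $0$ at its finite endpoints, and vanish outside these intervals. They are thus $H^1$ on the whole line. Almost everywhere on $\{\Psi_0=0\}$, both sides of \eqref{chain} vanish. The claim follows.

\medskip\noindent\emph{Step 2: the identities.} Formula \eqref{quad} follows from \eqref{chain} for $\beta$ and $\beta^2$, since the potential terms cancel. In the same way,
\begin{equation}\label{bilin}
\Re\langle\beta(G)\Psi_0,H\xi\rangle-\Re\langle\beta(G)\xi,\Phi\rangle=\int\beta'(G)|D|^2 .
\end{equation}
Take $\beta=\beta_M$ with $\beta_M(0)=0$, $0\leq\beta_M'\leq1$, and $\beta_M'=1$ on $[-M,M]$. Use the norm $\|\cdot\|_1^2=\langle\cdot,H\cdot\rangle$, and set $\xi_M=\beta_M(G)\Psi_0$ and $C_0=\int|G||\xi||\Phi|<\infty$. Since $|\beta_M(G)|\leq|G|$, \eqref{quad} and \eqref{bilin} give
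\[
\|\xi_M\|_1^2\leq C_0+\int\beta_M'(G)|D|^2\leq2C_0+\|\xi_M\|_1\|\xi\|_1 .
\]
So $\xi_M$ is bounded in $\cH^1$. It converges to $\xi$ in $L^2$, hence weakly in $\cH^1$. Letting $M\to\infty$ in \eqref{bilin} and using Fatou's lemma, we obtain \eqref{D-bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-RG}]
\emph{Step 1: reduction to Proposition \ref{prop-time}.} Suppose that some $\partial_t^k(v_1-v_2)(0)$ is not constant in space, and take the smallest such $k$. Adding a function of $t$ to a potential only changes the phase of the solution. We may therefore assume that the derivatives of order less than $k$ vanish at $0$. By Taylor's formula,
\[
v_1(t)-v_2(t)=t^kg(t),\qquad g\in C^1([0,T];\cX),\qquad g(0)\text{ not constant}.
\]
Set
\[
\phi=\Psi_1-\Psi_2,\quad\Theta=\tfrac12(\Psi_1+\Psi_2),\quad H(t)=H\big(\tfrac12(v_1+v_2)(t)\big),\quad Z(t)=(\Sigma g(t))\Theta(t).
\]
After adding a constant to both potentials, $H(0)\geq1$. By Lemma \ref{lem-evol}, $Z\in C^1([0,T];\cH^{-1})$. The function $\phi$ solves \eqref{eq-phi}, and
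\[
2\Re\langle\phi(t),Z(t)\rangle=\int g(t)\,(\rho_{\Psi_1(t)}-\rho_{\Psi_2(t)})=0 .
\]
Write $G=\Sigma g(0)$ and $\Phi=H(0)\Psi_0\in\cH^1$. Proposition \ref{prop-time} shows that $\xi=G\Psi_0\in\cH^1$. We have $i\dot Z(0)=i(\Sigma\dot g(0))\Psi_0+G\Phi$, and
\[
\langle\xi,(\Sigma\dot g(0))\Psi_0\rangle=\int G\,(\Sigma\dot g(0))\,|\Psi_0|^2
\]
is real. Hence \eqref{eq-id} says that the right-hand side of \eqref{D-bound} vanishes. We conclude that $D=0$.

\medskip\noindent\emph{Step 2: case (b).} Here $G$ is locally absolutely continuous on almost every coordinate line, so $D=\Psi_0\nabla G$. Thus $\int\rho_{\Psi_0}|\nabla g(0)|^2=0$. Hence $g(0)$ is constant, a contradiction.

\medskip\noindent\emph{Step 3: case (a).} By Fubini's theorem, $G$ is not constant. Choose $c$ such that both $\{G\leq c\}$ and $\{G>c\}$ have positive measure. Choose $\beta$ as in Lemma \ref{lem-chain}, zero on $(-\infty,c]$ and positive on $(c,\infty)$, and set $\widetilde\Psi=\beta(G)\Psi_0$. By Proposition \ref{prop-ucp}, $\Psi_0\neq0$ almost everywhere, so $\widetilde\Psi\neq0$.

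Let $E$ be the ground state energy of $H(v_0)$. Since $D=0$, \eqref{quad} gives $\langle\widetilde\Psi,(H(v_0)-E)\widetilde\Psi\rangle=0$. So $\widetilde\Psi$ is a ground state, and it vanishes on $\{G\leq c\}$. This contradicts Proposition \ref{prop-ucp}.

\medskip
Finally, if $v_1-v_2$ is analytic, its image in $\cX/\R$ is analytic and flat at $0$, hence zero. The last assertion of the theorem follows from Proposition \ref{prop-ucp}.
\end{proof}

\section{Proof of the stability estimate}\label{sec-stab}
By Lemma \ref{lem-evol} and the Kato--Rellich theorem, $\Psi_j\in C^1([0,T];H^1)\cap C([0,T];H^2)$. Sobolev embeddings in one particle variable then give $\rho_j\in C([0,T];W^{1,6}\cap W^{2,3/2})$. In particular $\rho_j$ is continuous.

\begin{lemma}[Force balance]\label{lem-force}
For real $f\in C_c^\infty(X)$, set $F=\Sigma f$ and
\[
\mathcal B_f(\phi,\Theta)=4\Re\int\nabla^2F(\nabla\overline\phi,\nabla\Theta)+2\int W\div\big(\Re(\overline\phi\,\Theta)\nabla F\big).
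\]
Then
\begin{gather}
\frac{d^2}{dt^2}\int f\rho_j+\int\Delta f\,\Delta\rho_j=2\int v_j\div(\rho_j\nabla f)+\mathcal B_f(\Psi_j,\Psi_j),\label{force}\\
|\mathcal B_f(\phi,\Theta)|\leq C\|f\|_{W^{2,3}}\|\phi\|_{H^1}\|\Theta\|_{H^2}.\label{B-bound}
\end{gather}
\end{lemma}

\begin{proof}
We drop the index $j$. The operator $L=2\nabla F\cdot\nabla+\Delta F$ is skew-symmetric, and $\frac d{dt}\int f\rho=\langle\Psi,-iL\Psi\rangle$. Hence $\frac{d^2}{dt^2}\int f\rho=2\Re\langle H(v)\Psi,L\Psi\rangle$. Now
\[
2\Re\langle-\Delta\Psi,L\Psi\rangle=4\int\nabla^2F(\nabla\overline\Psi,\nabla\Psi)-\int\Delta^2F\,|\Psi|^2,\qquad
\Re(\overline\Psi L\Psi)=\div(|\Psi|^2\nabla F).
\]
For $i\neq l$, the term $v(x_i)\div_{x_l}(|\Psi|^2\nabla f(x_l))$ has integral zero. This proves \eqref{force}.

In three dimensions, multiplication by a function in $L^p+L^\infty$ maps $H^s$ to $L^2$ for $(p,s)=(2,\frac74)$, $(3,1)$, $(4,\frac34)$ and $(12,\frac14)$. Also $\|\nabla f\|_{L^{12}}\leq C\|f\|_{W^{2,3}}$. In a product $w(x_i-x_l)\nabla f(x_m)$, one of the indices $i,l$ differs from $m$. We estimate $w$ by derivatives in that variable, which commute with $\nabla f(x_m)$, and then estimate $\nabla f$ by derivatives in $x_m$. This gives
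\[
\big\|W|\nabla F|\Theta\big\|_{L^2}+\big\||W|^{1/2}|\nabla F|\nabla\Theta\big\|_{L^2}+\big\||\nabla^2F|\nabla\Theta\big\|_{L^2}\leq C\|f\|_{W^{2,3}}\|\Theta\|_{H^2}.
\]
In $\mathcal B_f$, these terms are paired with $\nabla\phi$, $|W|^{1/2}\phi$ and $\nabla\phi$ respectively. The remaining term is at most $2\|\phi\,\Delta F\|_{L^2}\|W\Theta\|_{L^2}$. Estimate \eqref{B-bound} follows.
\end{proof}

Set $\mathcal L_t=\div(\rho_2(t)\nabla\cdot)$ and
\[
[g]_t=\sup\Big\{\Big|\int g\,\mathcal L_tf\Big|:\ f\in C_c^\infty(X),\ \|f\|_{W^{2,3}}\leq1\Big\}.
\]
By density, any compactly supported $f\in W^{2,3}$ may be used as a test function.

\begin{lemma}\label{lem-ell}
There is $C>0$ such that $\|g\|_\cX\leq C[g]_t$ for all $t\in[0,T]$ and all $g\in\cX$ satisfying the conditions imposed on $(v_1-v_2)(t)$ in (i), respectively (ii).
\end{lemma}

\begin{proof}
\emph{Case (i).} The operator $\mathcal L_t:W^{2,3}\to L^3$ is a compact perturbation of $\rho_2\Delta$, because $\nabla\rho_2\in L^6$ and $W^{1,3}$ embeds compactly in $L^6$. It has index zero, and its kernel consists of the constants. It is thus an isomorphism between the subspaces of mean zero. It depends continuously on $t$, so the inverses are uniformly bounded. The estimate follows by duality.

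\medskip\noindent\emph{Case (ii).} Write $B=B_R$. For the same reasons, $\mathcal L_t:W^{2,3}\cap W_0^{1,3}(B)\to L^3(B)$ has a uniformly bounded inverse. Given $h\in L^3(B)$, extend $\mathcal L_t^{-1}h$ to a $W^{2,3}$ function supported in $B_{2R}$, and use it as a test function. We obtain
\begin{equation}\label{local}
\|g\|_{L^{3/2}(B)}\leq C[g]_t+C\|g\|_{L^\infty(\R^3\setminus B)} .
\end{equation}
The mean value property and the maximum principle give $|g(x)|\leq C|x|^{-1}\|g\|_{L^{3/2}(B)}$ for $|x|\geq3R/4$. So it suffices to bound $\|g\|_{L^{3/2}(B)}$.

Suppose that $\|g_m\|_{L^{3/2}(B)}=1$ and $[g_m]_{t_m}\to0$. Along a subsequence, $t_m\to t$, and $g_m\to g$ weakly in $L^{3/2}(B)$ and uniformly outside $B$. The limit is harmonic in $\{|x|>R/2\}$, tends to $0$ at infinity, and satisfies $[g]_t=0$. By \eqref{local}, $g\neq0$.

We check that $g\in W^{2,3}_{\rm loc}$. Let $\chi\in C_c^\infty(B)$ equal $1$ on $B_{3R/4}$, and set $h=-\mathcal L_t((1-\chi)g)\in L^3_{\rm loc}$. Then $\int\chi g\,\mathcal L_tf=\int hf$ for all test functions $f$. In particular $h$ is supported in $B$. It follows that $\chi g-\mathcal L_t^{-1}h$ annihilates $\mathcal L_t(W^{2,3}\cap W_0^{1,3}(B))=L^3(B)$. So $\chi g=\mathcal L_t^{-1}h\in W^{2,3}(B)$.

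We may now test with $f=\chi(\cdot/\lambda)g$ and let $\lambda\to\infty$. Since $\rho_2\in L^1$, this gives $\int\rho_2|\nabla g|^2=0$. Thus $g$ is constant in $B$. By analyticity it is constant in $\R^3$, hence zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
Let $\phi=\Psi_1-\Psi_2$ and $g=v_1-v_2$. Subtracting the two identities \eqref{force} gives
\[
2\int g\,\mathcal L_tf=\frac{d^2}{dt^2}\int fr+\int\Delta f\,\Delta r-2\int v_1\div(r\nabla f)-\mathcal B_f(\phi,\Psi_1+\Psi_2).
\]
By Sobolev embedding, $\|\div(r\nabla f)\|_{L^1\cap L^2}\leq C\|r\|_{W^{2,3/2}}\|f\|_{W^{2,3}}$. So \eqref{B-bound} and Lemma \ref{lem-ell} yield
\begin{equation}\label{g-bound}
\|g(t)\|_\cX\leq C\big(\|\phi(t)\|_{H^1}+\mathcal D(t)\big).
\end{equation}

After adding a constant to both potentials, the relative energy $\mathcal E=\langle\phi,H(v_2)\phi\rangle$ is comparable to $\|\phi\|_{H^1}^2$. We have $i\dot\phi=H(v_2)\phi+(\Sigma g)\Psi_1$, and therefore
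\[
\dot{\mathcal E}=\langle\phi,(\Sigma\dot v_2)\phi\rangle-2\Re\langle\dot\Psi_1-\dot\Psi_2,(\Sigma g)\Psi_1\rangle .
\]
Since $2\Re\langle\dot\Psi_j,(\Sigma g)\Psi_j\rangle=\int g\,\partial_t\rho_j$, this becomes
\[
\dot{\mathcal E}=\langle\phi,(\Sigma\dot v_2)\phi\rangle+2\Re\langle\dot\Psi_2,(\Sigma g)\phi\rangle-\int g\,\partial_tr .
\]
No derivative of $g$ appears. As $\dot\Psi_2$ is bounded in $H^1$, \eqref{g-bound} gives
\[
\dot{\mathcal E}\leq C\mathcal E+C\|g\|_\cX(\mathcal E^{1/2}+\mathcal D)\leq C(\mathcal E+\mathcal D^2).
\]
Gronwall's lemma and \eqref{g-bound} prove \eqref{stab}.
\end{proof}

\section{The weighted estimate in time: proof of Proposition \ref{prop-time}}\label{sec-time}
The statement is unchanged if $(H,\phi,Z)$ is replaced by $(H+c,e^{-ict}\phi,e^{-ict}Z)$. We may therefore assume $K:=H(0)\geq1$, and use the norms $\|\cdot\|_{\pm1}=\|K^{\pm1/2}\cdot\|$. We may also assume $\xi\neq0$. Constants below do not depend on $\tau\geq1$.

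\medskip\noindent\emph{Step 1: inversion of the frozen operator.} Set
\[
\eta=(K+i\tau)^{-1}\xi\in\cH^1,\qquad m=\|\eta\|_1 .
\]
Then $m^2=\Re\langle\eta,\xi\rangle=\langle\xi,K(K^2+\tau^2)^{-1}\xi\rangle$. By the spectral theorem,
\begin{equation}\label{m}
m\leq\|\xi\|_{-1},\qquad 0<c\leq\tau m,\qquad\tau m\uparrow\|\xi\|_1\in(0,\infty]\quad\text{as }\tau\to\infty .
\end{equation}

\noindent\emph{Step 2: a bound for $\phi$.} Since $\xi-K\eta=i\tau\eta$, the function $\psi=\phi+t^k\eta$ solves
\[
i\dot\psi-H(t)\psi=t^k\big(Z-\xi-(H(t)-K)\eta\big)+i\big(\tau t^k+kt^{k-1}\big)\eta .
\]
The first term on the right vanishes at $t=0$, and its derivative is $O(t^k)$ in $\cH^{-1}$. The second belongs to $\cH^1$. Moreover $\psi(0)=\eta$ if $k=0$, and $\psi(0)=0$ otherwise. Lemma \ref{lem-evol} and \eqref{m} give
\begin{equation}\label{phi-bound}
\|\phi(t)\|_1\leq C\big(t^{k+1}+t^km+\tau t^{k+1}m\big)\leq Ct^k(1+\tau t)m .
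\end{equation}

\noindent\emph{Step 3: absorption of the freezing error.} We have $\langle\eta,K\phi\rangle=\langle\xi,\phi\rangle+i\tau\langle\eta,\phi\rangle$. Hence \eqref{eq-phi} gives
\[
\frac d{dt}\big(ie^{-\tau t}\langle\eta,\phi\rangle\big)=e^{-\tau t}\Big(\langle\xi,\phi\rangle+t^k\langle\eta,Z\rangle+\langle\eta,(H(t)-K)\phi\rangle\Big).
\]
We integrate over $[0,T]$ and take real parts. The operator $H(t)-K:\cH^1\to\cH^{-1}$ has norm $O(t)$. So, by \eqref{phi-bound}, the last term and the boundary term at $T$ contribute $O(\tau^{-k-2}m^2)$. By hypothesis, $\Re\langle\xi,\phi\rangle=-\Re\langle\phi,Z-\xi\rangle$. Therefore
\begin{equation}\label{weighted}
m^2\int_0^Te^{-\tau t}t^k\,dt+\int_0^Te^{-\tau t}\Re\langle t^k\eta-\phi,Z-\xi\rangle\,dt=O(\tau^{-k-2}m^2).
\end{equation}
The first term is at least $c\tau^{-k-1}m^2$, so it absorbs the right-hand side for large $\tau$. The second is $O(\tau^{-k-2}m)$, because $\|Z-\xi\|_{-1}\leq Ct$. It follows that $\tau m$ is bounded. By \eqref{m}, $\xi\in\cH^1$.

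\medskip\noindent\emph{Step 4: passage to the limit.} We now know that $\tau\eta\to-i\xi$ in $\cH^1$. Letting $\tau\to\infty$ in \eqref{phi-bound} gives $\|\phi(t)\|_1\leq Ct^{k+1}$. Integrating \eqref{eq-phi} then shows that
\[
t^{-k-1}\phi(t)\to-\frac{i\xi}{k+1}\quad\text{as }t\to0,
\]
in $\cH^{-1}$, hence weakly in $\cH^1$. Also $(Z-\xi)/t\to\dot Z(0)$ in $\cH^{-1}$. Multiply \eqref{weighted} by $\tau^{k+3}$, rescale $t$ by $\tau$, and use dominated convergence. We obtain
\[
k!\,\|\xi\|_1^2+\Big((k+1)!-\frac{(k+2)!}{k+1}\Big)\Re\langle-i\xi,\dot Z(0)\rangle=0 .
\]
The number in parentheses is $-k!$, so this is \eqref{eq-id}. \qed

\section{Unique continuation from the boundary: proof of Proposition \ref{prop-ucp}}\label{sec-ucp}
Write $V=\Sigma v_0+W=\sum_aV_a\circ\pi_a$.

\begin{lemma}[Doubling]\label{lem-doubling}
Let $u\in H^1_{\rm loc}(\R^n)$ be a nonzero solution of $\Delta u=Vu$, and let $y_0\in\R^n$. Then $M(\varrho)=\|u\|_{L^2(y_0+B_\varrho)}$ is positive for all $\varrho>0$, and $M(4\varrho)/M(\varrho)$ stays bounded as $\varrho\to0$.
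\end{lemma}

\begin{proof}
Let $\delta>0$ be small, depending only on the constants in \eqref{sob} and \eqref{carl}. There is $R>0$ such that each $V_a$ has $L^{3/2}$ norm at most $\delta$ on every ball of radius $4R$. This norm is invariant under the scaling of the equation, so we may take $R=1$ and $y_0=0$. Testing the equation against $\overline u$ times the square of a cut-off, and using \eqref{sob}, we get Caccioppoli's inequality
\begin{equation}\label{cacc}
\varrho\|\nabla u\|_{L^2(B_{3\varrho/4})}\leq CM(\varrho),\qquad\varrho\leq4 .
\end{equation}
If $h$ is supported in $B_\lambda$, H\"older's inequality gives $\|h\|_{Y_a^{6/5}}\leq C\lambda\|h\|_{L^2}$ and $\|h\|_{L^2}\leq C\lambda\|h\|_{Y_a^6}$.

Assume first that $M(1)>0$, and let $\varrho\leq1/4$. Let $\chi$ be a standard cut-off, equal to $1$ on $\{\varrho/2\leq|y|\leq2\}$ and supported in $\{\varrho/4\leq|y|\leq3\}$. Apply \eqref{carl} to $\chi u$ with $f_a=(V_a\circ\pi_a)\chi u$, adding $[\Delta,\chi]u$ to one of the $f_a$. By \eqref{sob}, the potential terms are absorbed in the left-hand side. With \eqref{cacc}, we find
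\[
\lambda^{-\tau-1}M(\lambda)\leq C4^\tau\varrho^{-\tau-1}M(\varrho)+C2^{-\tau}M(4),\qquad\varrho\leq\lambda\leq1,
\]
where $C$ does not depend on $\tau,\varrho,\lambda$. Fix an admissible $\tau$ for which the last term is at most $M(1)/2$. The choice $\lambda=1$ shows that the first term on the right is positive and at least as large as the second. The choice $\lambda=4\varrho$ then gives $M(4\varrho)\leq2C4^{2\tau+1}M(\varrho)$.

In particular, every point at distance less than $1$ from the support of $u$ belongs to this support. So the support is $\R^n$, and the assumption $M(1)>0$ always holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ucp}]
Let $\Psi\neq0$ have bounded energy for $H=H(v_0)$, and set
\[
u(s,\cdot)=\sum_{j\geq0}\frac{s^{2j+1}}{(2j+1)!}H^j\Psi .
\]
Then $u\in C^\infty(\R;\cH^1)$ is odd in $s$, and $\partial_su(0,\cdot)=\Psi$. Both $u$ and $\partial_su$ solve $\Delta_yu=Vu$.

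Suppose that $\{\Psi=0\}$ has positive measure. Let $x_0$ be a density point of this set, $y_0=(0,x_0)$, and
\[
u_\varrho(y)=\varrho^{n/2}M(\varrho)^{-1}u(y_0+\varrho y).
\]
Then $\|u_\varrho\|_{L^2(B_1)}=1$. By Lemma \ref{lem-doubling}, $u_\varrho$ is bounded in $L^2_{\rm loc}$ as $\varrho\to0$. The rescaled potentials $\varrho^2V_a(\pi_ay_0+\varrho\,\cdot)$ tend to $0$ in $L^{3/2}_{\rm loc}$. Caccioppoli's inequality, applied twice, shows that $u_\varrho$ and $\partial_su_\varrho$ are bounded in $H^1_{\rm loc}$.

Along a sequence, $u_\varrho$ therefore converges in $L^2_{\rm loc}$ to a nonzero harmonic function $h$, odd in $s$. By compactness of the trace, $\partial_su_\varrho(0,\cdot)\to\partial_sh(0,\cdot)$ in $L^2_{\rm loc}(\R^{3N})$. By the choice of $x_0$, these traces tend to $0$ locally in measure. So $h$ has zero Cauchy data on $\{s=0\}$. Hence $h=0$, a contradiction.
\end{proof}

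\section{The Carleman estimate: proof of Proposition \ref{prop-carl}}\label{sec-carl}
We argue componentwise. By mollification, we may assume that $u$ and the $f_a$ belong to $C_c^\infty(\R^n\setminus\{0\})$.

\subsection{Construction of the parametrix}
The operator $\mathcal N=\frac12(-\Delta+|y|^2-n)$ has spectrum $\N$. Let $U(\theta)=e^{-i\theta\mathcal N}$. The spectral projections of $\mathcal N$ are
\begin{equation}\label{proj}
\Pi_\ell=\frac1{2\pi}\int_0^{2\pi}e^{i\ell\theta}U(\theta)\,d\theta,\qquad\ell\in\N .
\end{equation}
For $r\in\R$, set
\[
\widetilde u(r,y)=e^{\sigma r-|y|^2/2}u(e^{-r}y),\qquad
\widetilde f_a(r,y)=-\tfrac12e^{(\sigma-2)r-|y|^2/2}f_a(e^{-r}y).
\]
These are Schwartz functions of $r$, with values in $L^2$ and in each $Y_b^p$. Since $\mathcal N(e^{-|y|^2/2}h)=e^{-|y|^2/2}(-\frac12\Delta+y\cdot\nabla)h$, we have
\[
(\partial_r+\mathcal N-\sigma)\widetilde u=\sum_a\widetilde f_a .
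\]
On the range of $\Pi_\ell$, this is a first-order differential equation. It is integrated forward from $-\infty$ if $\ell>\sigma$, and backward from $+\infty$ if $\ell<\sigma$. Equivalently, $\widetilde u=\sum_a\mathcal R(D_r)\widetilde f_a$, with the Fourier multiplier
\begin{equation}\label{res}
\mathcal R(\kappa)=\sum_\ell\frac{\Pi_\ell}{\ell-\sigma+i\kappa}=i\int_0^{2\pi}e^{i\sigma\theta}\mu(\kappa,\theta)U(\theta)\,d\theta,\qquad
\mu(\kappa,\theta)=\frac{e^{\kappa\theta}}{1+e^{2\pi\kappa}} .
\end{equation}
The second equality is checked on each layer, using $e^{2\pi i\sigma}=-1$. For $\kappa\leq0$ we have $|\kappa\partial_\kappa\mu|\leq|\kappa|\theta e^{-|\kappa|\theta}+2\pi|\kappa|e^{-2\pi|\kappa|}$. Since $\mu(-\kappa,2\pi-\theta)=\mu(\kappa,\theta)$, it follows that
\begin{equation}\label{mu}
|\mu|+|\kappa\partial_\kappa\mu|\leq2\quad\text{on }\R\times[0,2\pi].
\end{equation}

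\subsection{The restriction estimate}
\begin{lemma}\label{lem-restr}
For $a,b\in\mathcal A$ and bounded compactly supported functions $F,F'$,
\[
\int_0^{2\pi}|\langle F',U(\theta)F\rangle|\,d\theta\leq C\|F\|_{Y_a^{6/5}}\|F'\|_{Y_b^{6/5}} .
\]
\end{lemma}

\begin{proof}
In this proof, $\|\cdot\|$ is the norm, or the operator norm, of $L^2(\R^n)$. Let $P$ be the function $z\mapsto\|F\|_{L^2(\pi_a^{-1}(z))}^{2/5}$, normalized in $L^3(\R^3)$ and regarded as a function of $\pi_ay$. Then $P$ is bounded, and $F=Pf$ with $\|f\|=\|F\|_{Y_a^{6/5}}$. Write likewise $F'=Qg$, with $Q$ a function of $\pi_by$. We prove that
\begin{equation}\label{PQ}
\int_0^{2\pi}|\langle Qg,U(\theta)Pf\rangle|\,d\theta\leq C\|f\|\|g\|
\end{equation}
for all $f,g\in L^2$ and all bounded $P,Q\geq0$ of norm one in $L^3(\R^3)$.

\medskip\noindent\emph{Step 1: dispersion.} If $a\cdot b\neq0$, then for all bounded $p,p'\in L^2(\R^3)$,
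\begin{equation}\label{disp}
\|(p'\circ\pi_b)U(\theta)(p\circ\pi_a)\|\leq\big(2\pi|a\cdot b||\sin\theta|\big)^{-3/2}\|p\|_{L^2(\R^3)}\|p'\|_{L^2(\R^3)} .
\end{equation}
Indeed, by Mehler's formula, $U(\theta)$ is the Fourier transform followed by the unitary dilation by $\sin\theta$, up to multipliers of modulus one on both sides. So the norm is that of $p'(\sin\theta\,\pi_bD_y)\,p(\pi_ay)$. Since $\pi_a\pi_b^*=(a\cdot b)I$, we may use the coordinates $y=\pi_b^*z+y''$ with $y''\in\ker\pi_a$. The operator becomes $p'(\sin\theta\,D_z)\,p((a\cdot b)z)$. It acts on $z$ alone, and its Hilbert--Schmidt norm on $L^2(\R^3)$ is the right-hand side of \eqref{disp}.

\medskip\noindent\emph{Step 2: one level set.} For $j\in\mathbb Z$, let $P_j$ and $f_j$ be the products of $P$ and $f$ with $\mathbf 1_{\{2^j\leq P<2^{j+1}\}}$. Define $Q_j$ and $g_j$ similarly. Then $\|P_j\|_{L^2(\R^3)}^2\leq2^{-j}$. By \eqref{proj} and \eqref{disp},
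\[
\|P_j\Pi_\ell\|^2=\|P_j\Pi_\ell P_j\|\leq C\int_0^{2\pi}\min\big(4^j,2^{-j}|\sin\theta|^{-3/2}\big)\,d\theta\leq C .
\]
Parseval's identity in $\theta$ gives
\begin{equation}\label{smooth}
\int_0^{2\pi}\|P_jU(\pm\theta)h\|^2\,d\theta=2\pi\sum_\ell\|P_j\Pi_\ell h\|^2\leq C\|h\|^2,
\end{equation}
and the same holds for $Q_j$.

\medskip\noindent\emph{Step 3: the case $a\cdot b\neq0$.} Let $j\geq j'$ and $\delta>0$. On $\{|\sin\theta|\leq\delta\}$ we use the Cauchy--Schwarz inequality and \eqref{smooth} with $h=Q_{j'}g$. On the complement we use \eqref{disp}. This gives
\[
\int_0^{2\pi}|\langle Q_{j'}g,U(\theta)P_jf\rangle|\,d\theta\leq C\big(2^{j'}\delta^{1/2}+2^{-(j+j')/2}\delta^{-1/2}\big)\|f_j\|\|g_{j'}\| .
\]
For $\delta=2^{-(j+3j')/2}$, the right-hand side is at most $C2^{-|j-j'|/4}\|f_j\|\|g_{j'}\|$. The case $j<j'$ is symmetric. Summing by Young's inequality on $\mathbb Z$ proves \eqref{PQ}.

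\medskip\noindent\emph{Step 4: the case $a\cdot b=0$.} Step 3 with two equal vectors, together with \eqref{proj}, gives $\|P\Pi_\ell\|+\|Q\Pi_\ell\|\leq C$. So \eqref{smooth} also holds for $P$ and $Q$. Factor $U=U_aU_bU_0$ along the orthogonal variables $\pi_ay$, $\pi_by$ and the remaining ones. Operators acting on different variables commute, so $QUP=U_aP\,U_0\,QU_b$. Hence
\[
|\langle Qg,U(\theta)Pf\rangle|\leq\|PU_a(-\theta)g\|\,\|QU_b(\theta)f\|=\|PU(-\theta)g\|\,\|QU(\theta)f\| .
\]
The Cauchy--Schwarz inequality in $\theta$ gives \eqref{PQ}.
\end{proof}

\subsection{$L^p$ estimates on the parametrix}
By \eqref{res}, \eqref{mu} and Lemma \ref{lem-restr}, $\mathcal R$ is a $C^1$ function with values in the bounded operators from $E=Y_a^{6/5}$ to $E'=Y_b^6$. Moreover $\|\mathcal R(\kappa)\|+\|\kappa\mathcal R'(\kappa)\|\leq C$, uniformly in $\kappa$ and $\sigma$.

We use Weis's multiplier theorem \cite{Weis}. It states that if $E,E'$ are UMD spaces and the families $\{\mathcal R(\kappa)\}$ and $\{\kappa\mathcal R'(\kappa)\}$ are $R$-bounded, then $\mathcal R(D_r)$ maps $L^2(\R;E)$ to $L^2(\R;E')$, with a norm controlled by the $R$-bounds. Our spaces are Lebesgue spaces with values in a Hilbert space. They are therefore UMD, $E$ has cotype $2$, and $E'$ has type $2$ \cite{HNVW}. For independent random signs $\varepsilon_j$ and operators $S_j:E\to E'$ of norm at most one, we thus have
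\[
\mathbb E\Big\|\sum_j\varepsilon_jS_jh_j\Big\|_{E'}^2\leq C\sum_j\|h_j\|_E^2\leq C\,\mathbb E\Big\|\sum_j\varepsilon_jh_j\Big\|_E^2 .
\]
This means that bounded families are $R$-bounded. We conclude that
\begin{equation}\label{lifted}
\|\widetilde u\|_{L^2(\R;Y_b^6)}\leq C\sum_a\|\widetilde f_a\|_{L^2(\R;Y_a^{6/5})} .
\end{equation}

It remains to return to $u$. Let $\gamma_r(y)=\exp(\tau r-e^{2r}|y|^2/2)$. Changes of variables give
\[
\|\widetilde u(r)\|_{Y_b^6}=\|\gamma_ru\|_{Y_b^6},\qquad
\|\widetilde f_a(r)\|_{Y_a^{6/5}}=\tfrac12\|\gamma_rf_a\|_{Y_a^{6/5}},\qquad
\int_\R\gamma_r(y)^2\,dr=c_\tau^2|y|^{-2\tau},
\]
with $c_\tau^2=\Gamma(\tau)/2$. Since $6\geq2\geq6/5$, Minkowski's inequality yields
\[
c_\tau\big\||y|^{-\tau}u\big\|_{Y_b^6}\leq\|\widetilde u\|_{L^2(\R;Y_b^6)},\qquad
\|\widetilde f_a\|_{L^2(\R;Y_a^{6/5})}\leq c_\tau\big\||y|^{-\tau}f_a\big\|_{Y_a^{6/5}} .
\]
Together with \eqref{lifted}, this proves \eqref{carl}. \qed

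\appendix
\section{The evolution problem}
\begin{lemma}\label{lem-evol}
Let $v\in C^2([0,T];\cX)$ and $H(t)=H(v(t))$, on $\R^3$ or $\mathbb T^3$. Let $\phi_0\in\cH^1$, $f\in C^1([0,T];\cH^{-1})$ and $h\in C([0,T];\cH^1)$. The problem $i\dot\phi=H\phi+f+h$, $\phi(0)=\phi_0$, has a unique solution in $C([0,T];\cH^1)$, and
\begin{equation}\label{evol}
\|\phi(t)\|_1\leq C\Big(\|\phi_0\|_1+\|f(0)\|_{-1}+\int_0^t\big(\|\dot f\|_{-1}+\|h\|_1\big)\Big).
\end{equation}
If $f=h=0$ and $H(0)\phi_0\in\cH^1$, then $\phi\in C^1([0,T];\cH^1)$.
\end{lemma}

\begin{proof}
For $c$ large, the forms of $A(t)=H(t)+c$ are uniformly coercive on $\cH^1$ and of class $C^2$ in $t$. For such forms, Kisy\'nski's theorem \cite{Kis} states that the homogeneous problem is uniquely solvable in $C([0,T];\cH^1)$, with a propagator that is strongly continuous on $\cH^1$. The function $\psi=\phi+A^{-1}f$ has to solve
\[
i\dot\psi=H\psi+h+cA^{-1}f+i\,\partial_t(A^{-1}f),
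\]
where the source is continuous with values in $\cH^1$. Duhamel's formula gives the first assertion.

For the second, consider the problem
\[
i\dot\zeta=H\zeta+\dot H\Big(\phi_0+\int_0^t\zeta\Big),\qquad\zeta(0)=-iH(0)\phi_0 .
\]
By \eqref{evol}, its Picard iterates satisfy $\|\zeta_{j+1}(t)-\zeta_j(t)\|_1\leq C\int_0^t\|\zeta_j-\zeta_{j-1}\|_1$. So they converge in $C([0,T];\cH^1)$ to a solution $\zeta$. For $\widetilde\phi=\phi_0+\int_0^t\zeta$, the function $i\partial_t\widetilde\phi-H\widetilde\phi$ has zero derivative and vanishes at $0$. Hence $\phi=\widetilde\phi\in C^1([0,T];\cH^1)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AEK} V. Adolfsson, L. Escauriaza, C. Kenig, Convex domains and unique continuation at the boundary, \emph{Rev. Mat. Iberoamericana} 11 (1995).
\bibitem{Can} \'E. Canc\`es, T. Duez, J. van Gog, A. B. Lauritsen, M. Lewin, J. Oldenburg, J. Toulouse, Variational and geometric time-dependent density-functional theory of electronic systems, arXiv:2611.21431.
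\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).
\bibitem{EV} L. Escauriaza, L. Vega, Carleman inequalities and the heat operator II, \emph{Indiana Univ. Math. J.} 50 (2001).
\bibitem{FT} M. Farzanehpour, I. V. Tokatly, Time-dependent density functional theory on a lattice, \emph{Phys. Rev. B} 86 (2012).
\bibitem{FLLS} S. Fournais, J. Lampart, M. Lewin, T. {\O}stergaard S{\o}rensen, Coulomb potentials and Taylor expansions in time-dependent density-functional theory, \emph{Phys. Rev. A} 93 (2016).
\bibitem{Gar} L. Garrigue, Unique continuation for many-body Schr\"odinger operators and the Hohenberg--Kohn theorem, arXiv:1804.07564; II. The Pauli Hamiltonian, \emph{Doc. Math.} 25 (2020).
\bibitem{HK} P. Hohenberg, W. Kohn, Inhomogeneous electron gas, \emph{Phys. Rev.} 136 (1964).
\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar, L. Weis, \emph{Analysis in Banach Spaces}, Vols. I and II, Springer, 2016 and 2017.
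\bibitem{IO} R. J. Iorio, M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, \emph{Comm. Math. Phys.} 27 (1972).
\bibitem{JLR} E. Jeong, S. Lee, J. Ryu, Unique continuation for the heat operator with potentials in weak spaces, arXiv:2109.10564.
\bibitem{JK} D. Jerison, C. E. Kenig, Unique continuation and absence of positive eigenvalues for Schr\"odinger operators, \emph{Ann. of Math.} 121 (1985).
\bibitem{KeT} M. Keel, T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
\bibitem{Kis} J. Kisy\'nski, Sur les op\'erateurs de Green des probl\`emes de Cauchy abstraits, \emph{Studia Math.} 23 (1964).
\bibitem{KoT} H. Koch, D. Tataru, Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients, \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{LT} K. Le Balc'h, L. Thabouti, Elliptic $L^p$ Carleman estimates near the boundary, quantitative unique continuation, and applications to controllability and stabilization, arXiv preprint, November 2026.
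\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{Lieb} E. H. Lieb, Density functionals for Coulomb systems, \emph{Int. J. Quantum Chem.} 24 (1983).
\bibitem{MZ} E. Malinnikova, J. Zhu, Doubling inequalities and propagation of smallness for Schr\"odinger equations with singular potentials, arXiv:2609.12192.
\bibitem{MDP} M. A. L. Marques, I. D'Amico, S. Pittalis, AI-assisted formal proofs for static and time-dependent density functional theory on lattices, arXiv:2611.32370.
\bibitem{Penz} M. Penz, The density-potential mapping in quantum dynamics, arXiv:1610.05552.
\bibitem{RvL} M. Ruggenthaler, R. van Leeuwen, Global fixed-point proof of time-dependent density-functional theory, \emph{EPL} 95 (2011).
\bibitem{RuG} E. Runge, E. K. U. Gross, Density-functional theory for time-dependent systems, \emph{Phys. Rev. Lett.} 52 (1984).
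\bibitem{vL1} R. van Leeuwen, Mapping from densities to potentials in time-dependent density-functional theory, \emph{Phys. Rev. Lett.} 82 (1999).
\bibitem{vL2} R. van Leeuwen, Key concepts in time-dependent density-functional theory, \emph{Int. J. Mod. Phys. B} 15 (2001).
\bibitem{Weis} L. Weis, Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity, \emph{Math. Ann.} 319 (2001).
\bibitem{YMB} Z.-H. Yang, N. T. Maitra, K. Burke, Effect of cusps in time-dependent quantum mechanics, \emph{Phys. Rev. Lett.} 108 (2012).
\end{thebibliography}
\end{document}
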